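\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Rate of Neck Pinching\\ for the Lagrangian Mean Curvature Flow of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of the neck at a nondegenerate neck pinch of the Lagrangian mean curvature flow in a Calabi--Yau surface. No symmetry is assumed. Treating the parameter of the Lawlor necks as an unknown function along the flow, we show that it is asymptotic to
$4e^{-1-\gamma}(T-t)\exp(-\sqrt{2|\ln(T-t)|})$,
where $\gamma$ is Euler's constant. This gives the exact blow-up rates of the second fundamental form and of the mean curvature, and sharpens recent results of {\sc Sz\'ekelyhidi} and of {\sc Lotay} and {\sc Oliveira}. At all other neck pinches the curvature grows faster by a power of $T-t$.
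\end{abstract}

\section{Introduction}

This paper is concerned with the Lagrangian mean curvature flow
\begin{equation}\label{flow}
\partial_t x=H=J\nabla\theta,\qquad \Omega|_{L_t}=e^{i\theta}\,dA,\qquad t\in[0,T),
\end{equation}
of smooth immersed Lagrangian surfaces $L_t$ in a Calabi--Yau surface $(X,g,J,\omega,\Omega)$. Either $X$ and $L_t$ are compact, or $X=\C^2$ and the $L_t$ are properly immersed with bounded area ratios. As in \cite{LSS,Sz}, the Lagrangian angle $\theta$ is single-valued and bounded, and $L_t$ is rational (exact, for instance).

A point $(x_0,T)$ near which the curvature is unbounded is a \emph{neck pinch} if some tangent flow there is the union of two transverse planes $P_1,P_2$ of multiplicity one with the same Lagrangian angle. We normalize this angle to be zero. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} proved that then every tangent flow at $(x_0,T)$ equals $P_1\cup P_2$, and that the singularity is formed by a shrinking Lawlor neck.

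These necks are explicit. On $T_{x_0}X$ the form $\re\Omega$ is the K\"ahler form of a second complex structure $I$, for which $\sigma:=\omega-i\im\Omega$ is holomorphic and $P_1,P_2$ are complex lines. Let $\alpha\in(0,\pi/2]$ be the angle between these lines and $\kappa:=\sin\alpha$. There are $I$-linear coordinates such that
\begin{equation}\label{frame}
w=0,\ |z|=|x|\ \mbox{ on }P_1,\qquad z=0,\ |w|=|x|\ \mbox{ on }P_2,\qquad \sigma=\kappa\,dz\wedge dw .
\end{equation}
The exact Lawlor necks are the stationary solutions
\[
N_\eps:=\{zw=\eps\},\qquad \eps\in\R\setminus\{0\}.
\]
Interchanging $P_1$ and $P_2$ changes the sign of $zw$.

In the programme of Thomas--Yau and Joyce \cite{TY,J}, neck pinches are the basic way in which a Lagrangian breaks into pieces. Examples with symmetry were studied in \cite{N,Wo,LO1}. Sz\'ekelyhidi \cite{Sz} introduced \emph{nondegenerate} neck pinches. He showed that they occur in compact $X$, that they are stable, and that every neck pinch can be perturbed to one of them. Lotay and Oliveira \cite{LO2} proved that $H$ is unbounded at these singularities, with some control of the rate. Precise rates have been obtained for specially constructed flows: in infinite time by Su, Tsai and Wood \cite{STW}, and in finite time by Stolarski and Su \cite{SS}, whose solutions have cohomogeneity one in $\C^n$, $n\ge3$, and curvature of order $(T-t)^{-K/2}$ with an integer $K\geq2$. These works leave open how fast the neck closes at the stable singularity of surfaces. We answer this question here.

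In a Darboux chart centred at $x_0$, put
\[
m(a):=\sup\big\{|\theta(x,t)|:\ x\in L_t,\ |x|^2+T-t\le a\big\}.
\]
Our nondegeneracy condition is
\begin{equation}\label{ND}
\limsup_{a\to0}a^{-\nu}m(a)=\infty\qquad\mbox{for some }\nu\in(0,\tfrac12).
\end{equation}
The nondegenerate pinches of \cite{Sz} satisfy it. For them the angle, with its mean removed and normalized in the Gaussian $L^2$ norm, converges to a nonzero stationary pair of constants. That norm therefore decays more slowly than any power of $T-t$, whereas it is $O((T-t)^{1/4})$ if (\ref{ND}) fails.

Below, $U$ is a sufficiently small fixed ball around $x_0$, $A$ is the second fundamental form, and $\sim$ means that the ratio tends to one as $t\to T$.

\begin{theo}\label{thm1}
Let $(x_0,T)$ be a neck pinch satisfying {\rm(\ref{ND})}. With Euler's constant $\gamma$, set
\[
\eps_*(t):=4e^{-1-\gamma}\,(T-t)\exp\Big(-\sqrt{2|\ln(T-t)|}\Big).
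\]
\begin{itemize}
\item[\rm(i)] After the planes are suitably labelled, $\eps_*(t)^{-1/2}L_t\to N_1$ as $t\to T$, smoothly on compact sets and with multiplicity one.
\item[\rm(ii)] $\displaystyle \sup_{L_t\cap U}|A|\sim\frac{\cos(\alpha/2)}{\sin^2(\alpha/2)}\,\eps_*(t)^{-1/2}$.
\item[\rm(iii)] $\displaystyle \sup_{L_t\cap U}|H|\sim\cos(\alpha/2)\,\frac{\eps_*(t)^{1/2}}{T-t}$.
\end{itemize}
\end{theo}

Thus the neck parameter depends, to leading order, neither on $L_0$, nor on $X$, nor on the planes. The curvature exceeds the type~I rate by a constant multiple of $\exp\sqrt{|\ln(T-t)|/2}$, and $H$ stays below that rate by the same factor. The remaining neck pinches are separated from these by a power of $T-t$; we do not determine their exact rates.

\begin{theo}\label{thm2}
Let $(x_0,T)$ be a neck pinch for which {\rm(\ref{ND})} fails. Then for every $\mu<\frac34$ there is $c>0$ such that
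\[
\sup_{L_t\cap U}|A|\ge c\,(T-t)^{-\mu}\qquad\mbox{for $t$ close to $T$}.
\]
\end{theo}

The guiding idea comes from work of Fila, King and Winkler \cite{FKW} on critical fast diffusion. There the equilibria form a family with a parameter $D$, and a solution is described by letting $D$ depend on $(x,t)$. The new unknown satisfies an equation without zero order term which is close to the heat equation away from the core, and it is controlled by explicit inner and outer comparison functions. We do the same with the parameter of $N_\eps$: our unknown is the restriction of $zw$ to $L_t$. In this way a scalar comparison principle becomes available for a flow of codimension two. Comparison does not locate the singular time, so we carry out the final matching with Duhamel's formula.

We also draw on other sources. The function $|zw|$ is used as an approximate subsolution in \cite{LSS}, and the diameter estimate in Lemma~\ref{conn} follows Neves \cite{N}. The factor $\exp(-\sqrt{2|\ln(T-t)|})$ is known from the Keller--Segel system \cite{HV,CGMN,M}, where it arises from a matching of the same kind.

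Section~\ref{S2} describes the decay of $\theta$. In Section~\ref{S3} we bound the neck from above and prove Theorem~\ref{thm2}. Parts (i) and (ii) of Theorem~\ref{thm1} are proved in Section~\ref{S4}, and part (iii) in Section~\ref{S5}.

\section{Decay of the Lagrangian angle}\label{S2}

We write $s:=T-t$, $\tau:=-\ln s$, $d^2:=|x|^2+s$ and $\Box:=\partial_t-\Delta_{L_t}$, so that $\Box\theta=0$. In the Darboux chart, $g,J,\Omega$ differ from their values at $0$ by $O(|x|)$, and $\sigma$ is extended with constant coefficients. We work on $U=B_{r_1}$ for $t\ge t_0$, and decrease $r_1$ and $s_0:=T-t_0$ when necessary. Constants $C,c$ do not depend on $x$ and $t$.

Area ratios are bounded by the monotonicity formula \cite{Hu}. Rationality means, for our purposes, that the periods of the Liouville form over loops of $L_t$ in the chart lie in $p\mathbb Z$ for a fixed $p>0$. We use White's theorem \cite{Wh} in the following form: where smooth flows with bounded area ratios converge as measures to a smooth static surface of multiplicity one, the convergence is smooth, up to the final time.

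By this theorem and the uniqueness of the tangent flow, for each $\delta>0$ the part of the flow with $|x|\ge\delta\sqrt s$ consists, near $(0,T)$, of two \emph{sheets}. They are graphs $w=w(z,t)$ and $z=z(w,t)$, smooth up to $t=T$. Their scale-invariant $C^k$ norms, and $\theta$ on them, tend to zero as $d\to0$.

Fix a small $\delta_0=\delta_0(\alpha)>0$. We call a radius $r$ \emph{graphical} at time $t$ if, for $t-r^2\le t'\le t$, the set $L_{t'}\cap\{r/4\le|x|\le4r\}$ consists of two such graphs with scale-invariant $C^2$ norms at most $\delta_0$. At graphical radii, interior parabolic estimates apply to the graphs and to $\theta$.

We have
\begin{equation}\label{basic}
\sigma|_{L_t}=-i\big(\sin\theta+O(|x|)\big)dA,\qquad
\Box|x|^2=-4+O(|x|),\qquad \Box(zw)=O(|\theta|+|x|).
\end{equation}
Indeed, $\Box f=-\operatorname{tr}_{TL_t}\nabla^2f$ for an ambient function $f$. The trace of $D^2(zw)$ over a complex line vanishes, and $TL_t$ is within $O(|\theta|+|x|)$ of a complex line. The first formula shows that
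\begin{equation}\label{dbar}
|\bar\partial w|\le C(|\theta|+|x|)\quad\mbox{on the first sheet},
\end{equation}
and likewise for $\bar\partial z$ on the second. All of this holds for any pair of complex lines near $P_1,P_2$, with the corresponding coordinates (\ref{frame}).

\begin{lem}\label{MP}
Let $\rho\le r_1$. Suppose that $|\Box f|\le\mu$ on $L_{t'}\cap B_\rho$ and $|f|\le\eta$ on $L_{t'}\cap\partial B_\rho$ for $t_1\le t'\le t$. Then
\[
\sup_{L_t\cap B_\rho}|f|\le\eta+\mu\rho^2+2e^{-(t-t_1)/\rho^2}\sup_{L_{t_1}\cap B_\rho}|f| .
\]
\end{lem}
\begin{proof}
By (\ref{basic}), $\Box(\rho^2-|x|^2)\ge3$ and
\begin{equation}\label{forget}
\Box\Big[e^{-(t'-t_1)/\rho^2}\big(2-|x|^2/\rho^2\big)\Big]\ge0\qquad\mbox{in }B_\rho .
\end{equation}
Apply the comparison principle to $\re(\zeta f)$ for each $\zeta\in\C$ with $|\zeta|=1$.
\end{proof}

\begin{lem}\label{angle}
We have $m(a)\to0$ as $a\to0$. If {\rm(\ref{ND})} holds, then $m(2a)/m(a)\to1$. In that case the planes can be labelled so that $\theta/m(s)$ tends to $-1$ on the first sheet and to $1$ on the second, uniformly for $\delta\sqrt s\le|x|\le\sqrt s/\delta$, for every $\delta>0$.
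\end{lem}
\begin{proof}
Lemma~\ref{MP} with $\rho=\delta\sqrt s$ and $t_1=t-s$ gives $\limsup_{a\to0}m(a)\le2e^{-1/\delta^2}\sup|\theta|$ for all $\delta$. This is the first claim.

Assume (\ref{ND}), fix a small $a_0$, and let $\bar m(a):=\sup_{a\le a'\le a_0}m(a')(a/a')^\nu$. Then $a^{-\nu}\bar m(a)\to\infty$ as $a\to0$. For any sequence $a_j\to0$, the functions
\[
\theta(\sqrt{a_j}\,x,T+a_jt)/\bar m(a_j)
\]
are bounded by $\max\{1,(|x|^2+|t|)^{\nu}\}$. Along a subsequence they converge on each sheet to a solution of the heat equation on $(P_i\setminus\{0\})\times(-\infty,0]$. This solution is bounded near $x=0$, so the singularity is removable. It is ancient and grows sublinearly, so it is a constant $c_i$. Applying Lemma~\ref{MP} in a small ball over a time interval of length one, we control the part near $x=0$ as well and obtain
\begin{equation}\label{lim}
m(aa_j)/\bar m(a_j)\to\max\{|c_1|,|c_2|\}\qquad\mbox{for every }a>0.
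\end{equation}

To see that this limit is not zero, choose $a_j'\in[a_j,a_0]$ with $m(a_j')(a_j/a_j')^\nu\ge\frac12\bar m(a_j)$. Then $a_j'\to0$ and $\bar m(a_j')\le2m(a_j')$. Hence (\ref{lim}), applied to $(a'_j)$, shows that $m(aa_j')/m(a_j')\to1$ for every $a$. If $a_j'/a_j$ were unbounded, the point $4^{-1/\nu}a_j'$ would contradict the definition of $\bar m(a_j)$. So $a_j'/a_j$ is bounded, and the limit in (\ref{lim}) is at least $\frac12$. Consequently $m(2a)/m(a)\to1$, and we may normalize by $m$ instead of $\bar m$, so that $\max|c_i|=1$. In particular $s=o(m(s)^2)$.

It remains to prove that $c_1+c_2=0$. The monotonicity formula, localized to $U$ after an isometric embedding of $X$ (see \cite{Hu,Wh}), reads
\[
\frac d{dt}\int_{L_t}f\varrho=\int_{L_t}\big(\Box f-f|V|^2\big)\varrho+O(1),\qquad f\in\{1,\theta,\theta^2\}.
\]
Here $\varrho$ is the cut-off backward heat kernel at $(0,T)$ and the vector field $V$ does not depend on $f$. The choices $f=1$ and $f=\theta^2$ give
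\[
\int_t^T\!\!\int|V|^2\varrho=o(1),\qquad \int_t^T\!\!\int\theta^2|V|^2\varrho\le Cm(s)^2 .
\]
With $f=\theta$, the Cauchy--Schwarz inequality now yields $\int_{L_t}\theta\varrho=o(m(s))$. Thus $c_1=-c_2=\pm1$. By continuity in $t$, the sign does not depend on the sequence.
\end{proof}

\section{Upper bound for the neck. Proof of Theorem \ref{thm2}}\label{S3}

In this section $b$ is a nondecreasing function with $b(0+)=0$ such that, for some $\nu\in(0,\frac12)$,
\begin{equation}\label{b}
m(a)+\sqrt a\le Cb(a),\qquad b(a')\le Cb(a)(a'/a)^\nu\quad\mbox{for }a\le a'.
\end{equation}
If (\ref{ND}) fails, we may take $b(a)=a^\nu$ with any $\nu<\frac12$. If it holds, we take $b(a):=\int_1^2m(\xi a)\,d\xi$. Then $b(a)/m(a)\to1$, $a|b'(a)|\le Cb(a)$, and every $\nu>0$ is admissible by Lemma~\ref{angle}.

Without an argument, $b$ stands for $b(s)$. With $E:=1+|x|/\sqrt s$, we have $|\theta|\le CbE$, and $|x||\nabla\theta|\le CbE$ at graphical radii.

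\begin{lem}\label{cauchy}
Let $f$ be of class $C^1$ on $\{\rho_1\le|z|\le\rho_2\}\subset\C$, and let $\av f(r)$ be its mean over $|z|=r$. Then $|\av f'(r)|\le2\sup_{|z|=r}|\bar\partial f|$, and for $2\rho_1\le|z|\le\rho_2/2$,
\[
\big|f(z)-\av f(|z|)\big|\le C\Big(\frac{\rho_1}{|z|}+\frac{|z|}{\rho_2}\Big)\sup|f|
+C\int|\bar\partial f(\zeta)|\,\frac{\min\{1,|z|/|\zeta|\}}{|\zeta-z|}\,dA(\zeta).
\]
\end{lem}
\begin{proof}
The first claim follows from $r\av f'=2\av{\bar z\,\bar\partial f}$. For the second, subtract from the Cauchy--Pompeiu formula its mean over the circle through $z$. The mean of $(\zeta-z)^{-1}$ is $1/\zeta$ if $|\zeta|>|z|$, and $0$ if $|\zeta|<|z|$.
\end{proof}

We do not yet know how fast the sheets approach $P_1$ and $P_2$, so we let the planes move. From now on the quantities in (\ref{frame}) carry the index $0$.

\begin{lem}\label{phi}
There are pairs of complex lines, depending smoothly on $t$, whose coordinates {\rm(\ref{frame})} $z,w,\kappa$ converge to $z_0,w_0,\kappa_0$ and have coefficients with time derivatives of size $O(b/s)$, such that
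\[
\varphi:=\kappa zw\qquad\mbox{satisfies}\qquad|\varphi|\le CbsE^3\quad\mbox{on }L_t\cap U.
\]
\end{lem}
\begin{proof}
Write the first sheet as $w_0=W(z_0,t)$. The function $f:=W(z_0,T)/z_0$ tends to zero at the origin, and $|\bar\partial f|\le Cb(|z_0|^2)/|z_0|$ by (\ref{dbar}). Let $a_1:=\av f$. Lemma~\ref{cauchy} with $\rho_1\to0$, together with (\ref{b}), gives
\[
r|a_1'(r)|+\sup_{|z_0|=r}|f-a_1(r)|\le Cb(r^2).
\]
Define $a_2$ in the same way from the second sheet. Take the lines $w_0=a_1(\sqrt s)z_0$ and $z_0=a_2(\sqrt s)w_0$. Their coordinates can be chosen as smooth functions of $(a_1,a_2)$, and then have the stated properties.

For $|z_0|=r\ge\sqrt s/2$ we have $|W_t|\le C|H|\le Cb(r^2)/r$ on $[t,T]$. Therefore
\[
|W(z_0,t)-a_1(\sqrt s)z_0|\le Crb(r^2)+r|a_1(r)-a_1(\sqrt s)|\le CrbE .
\]
The second sheet is treated alike, and the bound for $\varphi$ follows where $|x|\ge\sqrt s$.

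Where $|x|\le\sqrt s$, (\ref{basic}) and the bound for the moving coefficients give
\begin{equation}\label{boxphi}
|\Box\varphi|\le Cb .
\end{equation}
Fix $s_1<s_0$ and consider, for $s_1\le s\le s_0$, the comparison function
\[
\overline\varphi:=M\,b(s_1)\Big(\frac s{s_1}\Big)^\nu\big(2s-|x|^2\big).
\]
By (\ref{basic}) and (\ref{b}),
\[
\Box\overline\varphi\ge Mb(s_1)(s/s_1)^\nu\big(2-2\nu-C|x|\big)\ge cMb(s),\qquad \overline\varphi\ge cMb(s)s .
\]
For large $M$, independent of $s_1$, it follows that $\overline\varphi\ge|\varphi|$ on the parabolic boundary and hence inside. Now put $s=s_1$.
\end{proof}

The next lemma turns bounds on $\varphi$ into regularity.

\begin{lem}\label{reg}
Let $t_j\to T$, $\rho_j^2/(T-t_j)\to0$ and $\iota\in\{0,1\}$. Suppose that for every $R>0$,
\[
\sup\Big\{\frac{|\varphi-\iota\kappa_0\rho_j^2|}{\rho_j^2+|x|^2}:\ x\in L_t,\ |x|\le\sqrt s,\ t_j-R\rho_j^2\le t\le t_j\Big\}\to0 .
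\]
Then the flows $\rho_j^{-1}L_{t_j+\rho_j^2t}$, $t\le0$, converge to $N_\iota=\{z_0w_0=\iota\}$ with multiplicity one. The convergence is smooth on compact sets, which must avoid the origin if $\iota=0$.
\end{lem}
\begin{proof}
At each time, a subsequence converges to a closed current of locally finite mass supported in $N_\iota$. By the constancy theorem \cite[4.1.31]{F}, it has constant multiplicity on each component of the regular part of $N_\iota$.

For a large $R'$ we have $|zw|\ll|x|^2$ on $L_t\cap\{R'\rho_j\le|x|\le\sqrt s\}$. This set therefore splits into a part where $|w|\ll|z|$ and a part where $|z|\ll|w|$. The degree of $z$ on the first part is constant over the corresponding annulus, and it equals one near $|z|=\sqrt s/2$. The same holds for $w$ on the second part. So all multiplicities are one.

Since $\theta\to0$, the area form is $(1+o(1))\re\Omega$. Thus the area measures also converge to that of $N_\iota$, and White's theorem applies.
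\end{proof}

Lemmas~\ref{phi} and \ref{reg}, with $\iota=0$, show by contradiction that there is $C_0$ such that all radii between
\[
\lambda(t):=C_0\sqrt{bs}
\]
and $r_1$ are graphical. We call $r$ \emph{admissible} if all radii in $[r,r_1]$ are graphical. For admissible $r$, let $\Sigma(r,t)$ be the compact part of $L_t$ near the origin that is bounded by the circle $|z|=r$ on the first sheet and the circle $|w|=r$ on the second.

\begin{lem}\label{conn}
Any two points of $\Sigma(r,t)$ can be joined in $L_t\cap B_{Cr}$ by a path of length at most $Cr$.
\end{lem}
\begin{proof}
Near the origin, the constant form $\re\Omega(0)$ is exact and restricts to at least $\frac12dA$ on $L_t$. Hence $\Sigma(r,t)$ has no closed component. The number of its components is then one or two, independently of $r$ and $t$. If it were two, each component would be a flow whose tangent flow is a plane of multiplicity one. By White's theorem the curvature would be bounded near $(0,T)$, which is excluded. So $\Sigma(r,t)$ is connected.

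The integral of a primitive of $\re\Omega(0)$ over a closed curve is at most a constant times the square of its length. Therefore $|D|\le C|\partial D|^2$ for domains $D\subset L_t$ near the origin. Integrating this inequality, we see that intrinsic balls of radius $r$ centred in $\Sigma(r,t)$ have area at least $cr^2$. They lie in $B_{Cr}$, so only boundedly many of them can be disjoint. Thus $\Sigma(r,t)$ is covered by boundedly many intrinsic balls of radius $2r$, and the claim follows from connectedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Take $b(a)=a^\nu$. Along the two boundary circles of $\Sigma(\lambda,t)$, the tangent planes are close to $P_1$ and $P_2$, respectively. By Lemma~\ref{conn} the tangent plane turns by a fixed angle along a path of length at most $C\lambda$. Hence $\sup|A|\ge c/\lambda\geq cs^{-(1+\nu)/2}$, and $\nu<\frac12$ is arbitrary.
\end{proof}

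\section{Size of the neck. Proof of Theorem \ref{thm1} (i), (ii)}\label{S4}

From now on (\ref{ND}) holds and the planes are labelled as in Lemma~\ref{angle}. The function $b$ varies slowly, so $s\le Cb^k$ for every $k$. Put
\[
\ell:=\ln\frac1b,\qquad r_*:=b^{1/4}\sqrt s .
\]

The Liouville form $\vartheta:=\frac\kappa2\re(w\,dz-z\,dw)$ does not depend on the choice of coordinates (\ref{frame}), and $d\vartheta=-\omega$. By rationality it has a primitive on $L_t$ with values in $\R/p\mathbb Z$. Lemma~\ref{conn} shows that this primitive oscillates by at most $Cr^2$ on $\Sigma(r,t)$. If $r_1$ is small, it therefore lifts to a real function $\beta$ on $\Sigma(r_1,t)$.

Since $\omega(H,\cdot)=-d\theta$ on $L_t$, we can normalize $\beta$ so that $\partial_t\beta=\theta+\vartheta(H)$ along the flow. The functions $u_1:=\beta+\frac12\re\varphi$ and $u_2:=\beta-\frac12\re\varphi$ satisfy
\begin{equation}\label{du}
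du_1=\kappa\re(w\,dz),\qquad du_2=-\kappa\re(z\,dw),\qquad u_1-u_2=\re\varphi .
\end{equation}
We regard $u_1$ as a function of $(z,t)$ on the first sheet and $u_2$ as a function of $(w,t)$ on the second. Let $\av\cdot_1$ and $\av\cdot_2$ denote the means over $|z|=r$ and $|w|=r$ on these sheets. For admissible $r$, define
\[
\Psi(r,t):=\av{u_1}_1-\av{u_2}_2,\qquad \Theta(r,t):=\av\theta_1-\av\theta_2 .
\]
By (\ref{du}), $\im\varphi$ is an angular derivative of $\mp u_j$, so the means $\av\varphi_j$ are real. Moreover,
\begin{equation}\label{Psi}
r\partial_r\av{u_1}_1=\av\varphi_1,\qquad r\Psi_r=\av\varphi_1+\av\varphi_2,\qquad|\Psi|\le Cr^2 .
\end{equation}
In this section $\Delta$ is the Laplacian of $\R^2$.

\begin{lem}\label{eq}
For $r_*\le r\le r_1$, both $\Psi_t$ and $\Delta\Psi$ equal $\Theta+O(b^{5/4}E^4)$. For $\lambda\le r\le\sqrt s$ we have $|\partial_t\av\varphi_1|\le Cb$.
\end{lem}
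\begin{proof}
Let primes denote time derivatives of the moving coordinates at fixed $x$. The evolution of $\beta$ gives, at fixed $z$,
\[
\partial_tu_1=\theta+Q,\qquad Q:=\tfrac12\re\varphi'-\kappa\re(wz')=\re(k_1z^2+k_2zw+k_3w^2),
\]
where $|k_i(t)|\le Cb/s$. The mean of $z^2$ vanishes and $|w|\le|z|$, so $\av Q_1=O(b^2E^3)$ by Lemma~\ref{phi}. Also $\partial_t\av\varphi_1=r\partial_r\av{\theta+Q}_1=O(b)$ for $\lambda\le r\le\sqrt s$.

Next, $\Delta u_1=2\kappa\bar\partial w$. Hence $\sigma|_{L_t}$ is $-i\Delta u_1$ times the area form of the $z$-plane, and (\ref{basic}) yields
\[
\Delta u_1=\theta+O\big(\theta^2+|\theta||\nabla w|+|x|\big).
\]
For $r\ge r_*$, Lemma~\ref{phi} gives $|w|/r\le Cb^{1/2}E^3$. Interpolating with $r|\nabla^2w|\le C$, we get $|\nabla w|\le Cb^{1/4}E^3$. The same computations apply to $u_2$.
\end{proof}

We now show that $\varphi$ is almost constant in the neck. Put
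\[
h(t):=\av\varphi_1(\lambda(t),t),\qquad q:=h/s,\qquad \eps:=h/\kappa .
\]

\begin{lem}\label{const}
For admissible $r\le4\sqrt s$, for $t-s\le t'\le t$, and for $x\in L_t\cap B_{\sqrt s}$,
\begin{gather}
|\av\varphi_j-h|\le Cb(r^2+bs),\qquad |h(t)-h(t')|\le Cb(t-t'+bs),\label{h}\\
|\varphi-h|\le Cb^{5/4}s+Cb\sqrt s\,|x| .\label{close}
\end{gather}
\end{lem}
\begin{proof}
Apply Stokes' theorem to $\kappa w\,dz$ on the part of $L_t$ bounded by $|z|=r$ and $|w|=r'$. By (\ref{basic}),
\[
2\pi\big|\av\varphi_1(r)-\av\varphi_2(r')\big|=\Big|\int\sigma\Big|\le Cb(r^2+r'^2).
\]
This gives the first estimate in (\ref{h}). The second follows from it and Lemma~\ref{eq}, both used at the fixed radius $r=C\lambda(t)$.

On the first sheet, for $\lambda\le|z|\le4\sqrt s$, we have $|\varphi|\le Cbs$ and $|\bar\partial\varphi|\le Cb|z|$. Lemma~\ref{cauchy} and (\ref{h}) give
\[
|\varphi-h|\le Cbs\,\lambda/|z|+Cb\sqrt s\,|z|\qquad\mbox{for }2\lambda\le|z|\le2\sqrt s,
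\]
and similarly on the second sheet. This proves (\ref{close}) for $|x|\ge r_*/2$.

Inside, apply Lemma~\ref{MP} to $\varphi-h(t)$ with $\rho=r_*(t)$ and $t_1=t-b^{1/4}s$. The lateral values are $O(b^{5/4}s)$, by what was just proved and (\ref{h}). By (\ref{boxphi}), the other two terms are $O(b^{3/2}s)$ and $O(bs\exp(-b^{-1/4}))$.
\end{proof}

\begin{lem}\label{inner}
There is $C_1$ such that $r_0:=C_1(|h|+b^{5/4}s)^{1/2}$ is admissible, and
\begin{equation}\label{in1}
\Psi(r,t)=2h\ln\frac r{r_0}+O(r_0^2+br^2)\qquad\mbox{for }r_0\le r\le\sqrt s .
\end{equation}
Furthermore, $|q|\le Cb/\ell$, and $|\Psi|\le CbsE^3$ for $r_*\le r\le r_1$.
\end{lem}
\begin{proof}
Suppose that $\rho_j^2/(|h|+b^{5/4}s)\to\infty$ and $\rho_j^2/s\to0$ along times $t_j\to T$. Then $b\sqrt s/\rho_j\to0$, and (\ref{h}) and (\ref{close}) give the hypothesis of Lemma~\ref{reg} with $\iota=0$. This proves the existence of $C_1$. Integrating (\ref{Psi}) from $r_0$ with the help of (\ref{h}), we obtain (\ref{in1}).

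By Lemma~\ref{eq} and (\ref{Psi}), $\frac d{dt}\Psi(\sqrt s,t)=O(b)$ and $\Psi(\sqrt s,t)\to0$. Hence $|\Psi(\sqrt s,t)|\le Cbs$. Since $r_0^2\le Cbs$, formula (\ref{in1}) at $r=\sqrt s$ yields $|h|\ell\le Cbs$. The bound for $\Psi$ follows from (\ref{in1}) for $r\le\sqrt s$, and from (\ref{Psi}) and Lemma~\ref{phi} for $r\ge\sqrt s$.
\end{proof}

We turn to the outer region, where the neck acts on $\Psi$ as a point sink. In the next lemma, $q$ is regarded as a function of the remaining time $s$.

\begin{lem}\label{outer}
There is a locally Lipschitz function $B$ such that
\begin{equation}\label{ode}
B\sim2b,\qquad \frac{dB}{d\tau}=-q+O(b^{5/4}),
\end{equation}
and such that, at $r=\sqrt s/\ell^2$,
\begin{equation}\label{out}
\Psi(r,t)=Bs+\int_0^sq(s')\,ds'-\int_s^{s_0}q(s')k(s')\,ds'+O(bs\ell^{-4}).
\end{equation}
The kernel $k$, which depends on $s$, satisfies $|k(s')|\le C(s/s')^2$ for $s'\ge2s$, and
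\begin{equation}\label{k}
\int_s^{2s}|k|\,ds'\le Cs\ln\ell,\qquad\int_s^\infty k\,ds'=s\Big(\ln\frac{4s}{r^2}-\gamma+o(1)\Big).
\end{equation}
\end{lem}
\begin{proof}
Let $\chi$ be a smooth function which vanishes on $[0,1]$ and equals one on $[2,\infty)$. Put $\chi_*:=\chi(r/r_*)$, and regard
\[
\widetilde\Psi:=\chi_*\,\big(1-\chi(2r/r_1)\big)\Psi
\]
as a radial function on $\R^2$. Write $\widetilde\Psi_t-\Delta\widetilde\Psi=F_1+F_2$, where
\[
F_1:=\Psi\,\partial_t\chi_*-2\nabla\chi_*\cdot\nabla\Psi-\Psi\Delta\chi_*
\]
is supported in $r_*\le r\le2r_*$. Lemma~\ref{eq} gives $|F_2|\le Cb^{5/4}E^4$; this bound also absorbs the terms due to the outer cut-off. By (\ref{Psi}), (\ref{h}) and Lemma~\ref{inner},
\[
\int|F_1|\le Cbs,\qquad \int F_1=\int\Psi\,\partial_t\chi_*-\int\nabla\chi_*\cdot\nabla\Psi=-4\pi h+O(b^{3/2}s).
\]
As $F_1$ is radial, every smooth $f$ satisfies
\begin{equation}\label{sink}
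\int F_1f=-4\pi hf(0)+O\Big(b^{3/2}s\big(|f(0)|+s\sup_{B_{2r_*}}|D^2f|\big)\Big).
\end{equation}

Let $G_s$ be the heat kernel of $\R^2$, and define
\[
B_0:=\int\widetilde\Psi\,G_s,\qquad B:=-\int\widetilde\Psi\,\Delta G_s .
\]
Since $G_s$ and $\Delta G_s$ solve the backward heat equation, (\ref{sink}) gives
\[
\frac{dB_0}{dt}=-q+O(b^{5/4}),\qquad s\,\frac{dB}{dt}=-q+O(b^{5/4}).
\]
Also $B_0=O(bs)$, so that $B_0=\int_0^sq\,ds'+O(b^{5/4}s)$. Inserting $\Delta\widetilde\Psi=\widetilde\Psi_t-F_1-F_2$ into $B=-\int G_s\Delta\widetilde\Psi$, we find
\[
B=-\int_{r<r_1/2}\chi_*\Theta\,G_s+O(b/\ell).
\]
Lemma~\ref{angle} and dominated convergence now show that $B\sim2b$.

Let $r=\sqrt s/\ell^2$. For $s'>s$, let $K(y,s')$ be the mean over $|x|=r$ of
\[
G_{s'-s}(x-y)-G_{s'}(y)+(s-r^2/4)\,\Delta G_{s'}(y).
\]
Duhamel's formula, applied to $\widetilde\Psi$, $B_0$ and $B$, yields
\[
\Psi(r,t)-B_0-B\Big(s-\frac{r^2}4\Big)=\int K(\cdot,s_0)\widetilde\Psi(\cdot,t_0)+\int_s^{s_0}\!\!\int K(\cdot,s')\,(F_1+F_2)(\cdot,T-s')\,ds' .
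\]
In the definition of $K$ we have subtracted the circular mean of the Taylor polynomial of $G_{s'-s}(x-y)$ in $(x,s)$ of parabolic degree three. Therefore
\[
|D_y^jK|\le C(s/s')^2(s')^{-1-j/2}e^{-c|y|^2/s'}\qquad\mbox{for }s'\ge2s,\ j\le2 .
\]
For $s'\le2s$ we have $\int|K|E^4dy\le C$, and $|D_y^jK|\le Cr^{-2-j}$ on the convex hull of the support of $F_1$.

It follows that the initial term is $O(s^2)$ and that $F_2$ contributes $O(b^{5/4}s)$. By (\ref{sink}), $F_1$ contributes $-\int_s^{s_0}qk\,ds'+O(b^{3/2}s\ell^8)$, where, with $\eta:=r^2/4$,
\[
k(s'):=4\pi s'K(0,s')=\frac{s'}{s'-s}\,e^{-\eta/(s'-s)}-1-\frac{s-\eta}{s'} .
\]
This proves (\ref{out}) and the bounds for $|k|$. Finally, as $R\to\infty$,
\[
\int_0^Re^{-\eta/\xi}\,\frac{d\xi}\xi=\ln\frac R\eta-\gamma+o(1),\qquad
\int_0^R\big(e^{-\eta/\xi}-1\big)d\xi=-\eta\Big(\ln\frac R\eta-\gamma+1\Big)+o(1).
\]
Hence $\int_s^\infty k\,ds'=(s-\eta)(\ln(s/\eta)-\gamma)-\eta$, which gives (\ref{k}).
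\end{proof}

We match the two expansions twice. The first matching shows that the neck is not too small, and the second produces the constant.

\begin{lem}\label{first}
We have $q=\dfrac B\ell\Big(1+O\big(\frac{\ln\ell}\ell\big)\Big)$. In particular $\eps>0$ for $t$ near $T$, and $\eps^{-1/2}L_t\to N_1$ smoothly on compact sets, with multiplicity one.
\end{lem}
\begin{proof}
We know that $|q|\le Cb/\ell$, and $b/\ell$ is monotone and slowly varying. Comparing (\ref{in1}) with (\ref{out}) at $r=\sqrt s/\ell^2$, we therefore get
\[
q\ln\frac1{|q|+b^{5/4}}=B+O\Big(\frac{b\ln\ell}\ell\Big).
\]
The logarithm on the left is positive and at most $\frac54\ell$, so $q\ge cb/\ell$. It then equals $\ell+O(\ln\ell)$, which gives the formula for $q$. Now $b^{5/4}s=o(\eps)$ and $b\sqrt s=o(\sqrt\eps)$. By (\ref{h}) and (\ref{close}), Lemma~\ref{reg} applies with $\iota=1$ and $\rho_j^2=\eps(t_j)$, for any $t_j\to T$.
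\end{proof}

\begin{lem}\label{second}
With $y:=\ln(4s/\eps)-\gamma$, we have $B=q\,(y+o(1))$.
\end{lem}
\begin{proof}
On $N_1$, (\ref{du}) gives $u_1=\kappa_0\ln|z|+{\rm const}$ and $u_2=u_1-\kappa_0$, and the circle $|w|=R$ is the circle $|z|=1/R$. By Lemma~\ref{first}, for a fixed large $R$,
\[
\Psi(R\sqrt\eps,t)=h\big(2\ln R+1+o(1)\big).
\]
Integrating (\ref{Psi}) and using (\ref{h}), we obtain at $r=\sqrt s/\ell^2$
\begin{equation}\label{in2}
\Psi(r,t)=qs\Big(\ln\frac{r^2}\eps+1+o(1)\Big).
\end{equation}

By (\ref{ode}) and Lemma~\ref{first}, $d\ln B/d\tau=O(1/\ell)$. Hence $q(s')/q(s)=1+O(\ln\ell/\ell)$ for $s\le s'\le2s$. In view of (\ref{k}), replacing $q(s')$ by $q(s)$ on this interval changes (\ref{out}) by $O(qs\ln^2\ell/\ell)=o(qs)$. On $(0,s)$ and on $(2s,s_0)$ the same replacement costs $o(qs)$, by dominated convergence and the slow variation of $q\sim2b/\ell$. Thus
\[
\Psi(r,t)=Bs+qs\Big(1-\ln\frac{4s}{r^2}+\gamma+o(1)\Big).
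\]
Comparison with (\ref{in2}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1} {\rm(i), (ii)}]
We have $y\sim\ell$ and $q=4\kappa e^{-\gamma}e^{-y}$, where $\kappa\to\kappa_0$. Define $Y>1$ by
\[
B=4\kappa_0e^{-\gamma}\,Ye^{-Y}.
\]
Then $Y\to\infty$, and $Y=y+o(1)$ by Lemma~\ref{second}. That lemma and (\ref{ode}) also give
\[
\Big(1-\frac1Y\Big)\frac{dY}{d\tau}=-\frac{d\ln B}{d\tau}=\frac1{Y+o(1)} .
\]
In other words, $(Y-1+o(1))\,dY/d\tau=1$. Integration yields $\frac12Y^2-Y+o(Y)=\tau$, that is,
\[
y=\sqrt{2\tau}+1+o(1).
\]
Hence $\eps=4se^{-\gamma-y}\sim\eps_*$, and (i) follows from Lemma~\ref{first}.

Since $r_0\le C\sqrt\eps$, we have $|A|\le C/|x|$ for $|x|\ge C\sqrt\eps$. So $\sqrt\eps\,\sup|A|\to\max_{N_1}|A|$. Parametrize $N_1$ by the holomorphic curve $x(\zeta)$ with $z_0=e^\zeta$ and $w_0=e^{-\zeta}$. Then
\begin{equation}\label{N}
\min|x'|=2\sin\frac\alpha2,\qquad|x'\wedge x''|=2\sin\alpha,\qquad|A|=\frac{2|x'\wedge x''|}{|x'|^3}.
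\end{equation}
The maximum of $|A|$ is therefore $\cos(\alpha/2)/\sin^2(\alpha/2)$, which proves (ii).
\end{proof}

\section{Mean curvature. Proof of Theorem \ref{thm1} (iii)}\label{S5}

Here $\Delta$ is the Laplacian of $L_t$. We fix $t$ near $T$ and freeze $s,b,\ell,q,\eps,r_*$ at their values at time $t$. On $L_{t'}\cap B_{\sqrt s}$, for $t-s\le t'\le t$, Section~\ref{S4} and interior estimates give
\begin{equation}\label{der}
|x|\ge c\sqrt\eps,\qquad|\nabla^kA|\le C_k|x|^{-1-k},\qquad|\nabla^k\theta|\le C_kb|x|^{-k}.
\end{equation}
On this set we use the comparison function
\[
\psi:=\ln\frac{2s}{|x|^2+\eps},\qquad 0\le\psi\le C\ell .
\]
By (\ref{basic}), and because $s^{3/2}=o(\eps)$,
\[
\Box\psi\ge\frac{4\eps}{(|x|^2+\eps)^2}-\frac{C|x|}{|x|^2+\eps}\ge\frac{c\eps}{|x|^4}.
\]
Put $\rho:=\sqrt s/\ell^3$.

\begin{lem}\label{lap}
We have $|\Delta\theta|\le Cb\ell^2/s$ on $L_t\cap B_{4\rho}$, and $\Theta(\rho,t)\sim-2b$.
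\end{lem}
\begin{proof}
The induced metric evolves by $-2\langle H,A\rangle$, and $\Box\theta=0$. Hence (\ref{der}) gives $|\Box\Delta\theta|\le Cb^2|x|^{-4}$. In the ball of radius $\sqrt s/\ell$, starting at $t_1=t-s$, compare $\pm\Delta\theta$ with
\[
Cb\ell^2/s+Cb^2\psi/\eps+C(b/\eps)\,\psi_0,
\]
where $\psi_0$ is the function in (\ref{forget}) for this ball. At time $t$ we have $\psi_0\le2e^{-\ell^2}$. Since $b/\eps\le C\ell/s$, the first claim follows.

Next consider the first sheet between $|x|=r_*$ and $|x|=\delta\sqrt s$, over the same time interval. On the outer boundary $\theta+b=o(b)$ by Lemma~\ref{angle}, and on the inner boundary $\psi\ge c\ell$. Comparison, again with (\ref{forget}), gives at time $t$
\[
|\theta+b|\le o(b)+Cb\psi/\ell+Cbe^{-1/\delta^2}.
\]
On the circle $|z|=\rho$ we have $\psi=O(\ln\ell)$, and $\delta$ is arbitrary. So $\theta\sim-b$ there. In the same way $\theta\sim b$ on the circle $|w|=\rho$ of the second sheet.
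\end{proof}

\begin{lem}\label{grad}
On $L_t\cap B_\rho$,
\begin{equation}\label{gr}
|x||\nabla\theta|\le C\big(q+b(|x|/\rho)^{1/2}\big).
\end{equation}
On the rescaled surfaces $\eps^{-1/2}L_t$, the gradient of $\theta/q$ converges locally uniformly to the gradient of $-\ln|z_0|$ on $N_1$.
\end{lem}
\begin{proof}
By Lemma~\ref{lap} and the divergence theorem, there is $f=f(t)$ with the following property. For $r_0\le r\le\rho$, the outward flux of $\nabla\theta$ through the circle of radius $r$ is $2\pi f+O(b\ell^{-4})$ on the first sheet and $-2\pi f+O(b\ell^{-4})$ on the second.

By (\ref{dbar}), $z$ and $w$ are conformal coordinates on the sheets up to a relative error $O(b)$. With (\ref{der}) this gives $r\Theta_r=2f+O(b\ell^{-4})$. Every limit of $\theta/b$ on $\eps^{-1/2}L_t$ is a bounded harmonic function on $N_1\cong\C\setminus\{0\}$, hence a constant. So $\Theta(r_0,t)=o(b)$. Since $2\ln(\rho/r_0)\sim\ell$, Lemma~\ref{lap} yields
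\[
f\sim-2b/\ell\sim-q .
\]

Let $M(t)$ be the maximum over $L_t\cap\overline{B_\rho}$ of $|x||\nabla\theta|/(q+b(|x|/\rho)^{1/2})$, attained where $|x|=r$. Suppose that $M\to\infty$ along a sequence of times. Then $r/\rho\to0$ by (\ref{der}). Rescale space by $r$, subtract a constant from $\theta$, and divide by $M(q+b(r/\rho)^{1/2})$.

By Lemma~\ref{lap} and elliptic estimates, a subsequence converges in $C^1_{\rm loc}$ to a nonconstant harmonic function $v$, either on a punctured plane or on a dilate of $N_1$. This function has zero flux and satisfies $|x||\nabla v|\le\max\{1,|x|^{1/2}\}$. In the conformal coordinate $\zeta\in\C\setminus\{0\}$, the holomorphic function $\zeta\,\partial_\zeta v$ is thus $O(|\zeta|^{1/2}+|\zeta|^{-1/2})$, and so it is constant. Hence $v$ is an affine function of $\ln|\zeta|$. Having zero flux, it is constant, a contradiction.

This proves (\ref{gr}). The same argument at the scale $\sqrt\eps$ shows that, up to additive constants, every limit of $\theta/q$ is a multiple of $\ln|z_0|$. The multiple is $\lim f/q=-1$.
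\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1} {\rm(iii)}]
Recall that $|H|=|\nabla\theta|$. For $|x|\ge\rho$ we have $|H|\le Cb/\rho=o(q/\sqrt\eps)$. For $R\sqrt\eps\le|x|\le\rho$, (\ref{gr}) gives $|H|\le(C/R+o(1))\,q/\sqrt\eps$. Letting $R\to\infty$ and using Lemma~\ref{grad} and (\ref{N}), we conclude that
\[
\sup_{L_t\cap U}|H|\sim\frac q{\sqrt\eps}\,\max_{N_1}\big|\nabla\ln|z_0|\big|=\frac{q}{2\sqrt\eps\,\sin(\alpha/2)} .
\]
Since $q\sim\eps\sin\alpha/s$ and $\eps\sim\eps_*$, this is the assertion.
\end{proof}

\end{document}
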